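\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bC}{\bar C}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\begin{abstract}
Glynn-Adey and Zhu, and Papasoglu and Swenson, showed that volume does not control the area needed to subdivide a Riemannian 3-disk. We find the optimal exponent for this phenomenon on every closed manifold and for cycles of every dimension $k\ge2$. For any $\delta>0$, every closed manifold of dimension $n\ge3$ has metrics of bounded geometry and arbitrarily large volume $V$ whose mod~2 widths and systoles in all dimensions $2\le k\le n-1$ are at least $V^{1-\delta}$. The manifold also has triangulations of bounded degree with $N\to\infty$ top simplices such that every continuous map to $\R^{n-2}$ has a fibre meeting $N^{1-\delta}$ of them. In particular, the $n$-sphere can be made almost a topological expander in codimension $n-2$.
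\end{abstract}

\title{Almost linear widths on every closed manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We begin with the main results. Chains and homology have coefficients in $\Z_2$ unless we say otherwise.

\begin{theorem}\label{thmA}
Let $M$ be a closed connected smooth manifold of dimension $n\ge3$, and let $\delta>0$. There are Riemannian metrics on $M$ of arbitrarily large volume $V$ such that:
\begin{itemize}
\item The sectional curvatures lie in $[-1,1]$ and the injectivity radius is at least $1$.
\item For all $2\le k\le n-1$, every sweep-out of $M$ by $k$-cycles contains a cycle of mass at least $V^{1-\delta}$.
\item For all $2\le k\le n-1$, every $k$-cycle that is not a boundary has mass at least $V^{1-\delta}$.
\end{itemize}
\end{theorem}

Here a sweep-out is a family of flat $k$-cycles, continuous in the flat norm and parameterized by a finite complex $P$, whose gluing homomorphism $H_{n-k}(P)\to H_n(M)$ is non-zero \cite{Al,GZ}. The same construction gives a waist inequality for all continuous maps.

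\begin{theorem}\label{thmB}
Let $M$ and $\delta$ be as above. There are triangulations of $M$ with uniformly bounded vertex degrees and an arbitrarily large number $N$ of $n$-simplices such that, for every continuous map $M\to\R^{n-2}$, some point lies in the images of at least $N^{1-\delta}$ of the $n$-simplices.
\end{theorem}

\begin{remark}
The exponent $1$ cannot be increased. A manifold of bounded geometry has a triangulation with $O(V)$ simplices of unit size. Every homology class is then represented in a skeleton with mass $O(V)$, and the fibres of a generic simplexwise linear map to $\R^{n-k}$ have mass $O(V)$. For comparison, rescaling a fixed metric gives the exponent $k/n$. The statement about systoles fails for $k=1$ by Gromov's systolic inequality \cite{Gr83}.
\end{remark}

Both theorems follow from one combinatorial statement.

\begin{definition}
A \emph{family of $k$-cycles} in a simplicial complex $K$ consists of a finite simplicial complex $P$ and linear maps $\Theta:C_j(P)\to C_{j+k}(K)$ with $\partial\Theta=\Theta\partial$. In particular, vertices are sent to cycles. The \emph{size} of the family is the largest number of simplices in a chain $\Theta(p)$, where $p$ is a simplex of $P$. The family is \emph{essential} if $\Theta_*:H_j(P)\to H_{j+k}(K)$ is non-zero for some $j\geq0$.
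\end{definition}

\begin{theorem}\label{thmC}
Let $M$ and $\delta$ be as above. There are smooth triangulations of $M$ with uniformly bounded vertex degrees and an arbitrarily large number $N$ of $n$-simplices in which every essential family of $k$-cycles, $2\le k\le n$, has size at least $N^{1-\delta}$.
\end{theorem}

Papasoglu \cite{Pa} asked whether a Riemannian 3-disk can be swept out, or cut in two, by surfaces whose area is controlled by its volume, diameter and boundary area. Glynn-Adey and Zhu \cite{GZ} gave counterexamples for spheres and disks, using linked solid tori modelled on a construction of Burago and Ivanov \cite{BI}. Papasoglu and Swenson \cite{PS} used expanders to handle surfaces of any genus. To measure how badly such bounds fail, one normalizes the local geometry and lets the volume grow. This leads to two questions about a fixed manifold $M$.

\smallskip
\noindent Question 1: How large can the width of $M$ by $k$-cycles be, for a metric of bounded geometry and volume $V$?

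\noindent Question 2: How large can the mod 2 $k$-systole of such a metric be?
\smallskip

For $k=n-1$, Question 1 is settled by Adiprasito, Lackenby, Souto and Yashfe \cite{ALSY}, whose triangulations of a fixed manifold have bounded degree and expanding dual graphs. In higher codimension it is a form of Gromov's problem of constructing topological expanders \cite{Gr10}. Complexes of bounded degree with linear waist were found by Kaufman, Kazhdan and Lubotzky \cite{KKL} and by Evra and Kaufman \cite{EK}. Fr\k{a}czyk and Lowe \cite{FL} proved a linear waist inequality in codimension two for octonionic hyperbolic manifolds. These three families come from arithmetic groups, and their topology changes as they grow.

Question 2 goes back to Freedman's examples of mod 2 systolic freedom \cite{Fr}. Freedman and Hastings \cite{FH} used quantum codes to build a sequence of 11-manifolds whose systoles in dimensions 4 and 7 are linear in the volume up to logarithmic factors. Alpert, Balitskiy and Guth \cite{ABG} showed that the product of the systoles in dimensions $1$ and $n-1$ is always $O(V^{1+\delta})$. Theorem~\ref{thmA} answers both questions up to a factor $V^{o(1)}$, on any prescribed manifold and for all $k\ge2$ at once.

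A surface crossing one of the solid tori of \cite{BI,GZ} is large because it meets each of many parallel curves. In higher codimension, families of parallel cycles intersect one another, and the intersections cost volume. We replace parallel copies by the values of a polynomial on a finite grid. A few of these values say nothing about the value at a point $\omega$ off the grid, and this makes cycles large. On the other hand, interpolation recovers the value at $\omega$ of a \emph{product} of polynomials from a single sum over the grid, and this keeps the volume small. The Hurewicz theorem converts this algebra into a rule for subdividing a simplex. We control only the top-dimensional pieces of the rule. That is enough, because the other pieces do not affect the exponential growth rate when the rule is iterated.

\begin{remark}
The two properties of polynomials just mentioned are those behind Shamir's secret sharing \cite{Sh} and its use for multiplication \cite{BGW}. Protecting a computation against the inspection of a few of its values is the setting of \cite{ISW}. Lemma~\ref{lem:ideal} is in the spirit of Curtis's connectivity theorem \cite{Cu}, and Lemma~\ref{lem:interp} uses the polarization argument for divisible codes \cite{Wa}. The use of the Hurewicz theorem to reduce the volume of a map comes from \cite{Wh,BKS}. The last step of Lemma~\ref{lem:lower} is a filling argument in the manner of \cite{Al,Gr83}.
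\end{remark}

\subsection{Outline}
Section~\ref{sec2} states the properties of the subdivision rule as Proposition~\ref{prop:rule} and derives Theorem~\ref{thmC} from them. Section~\ref{sec3} constructs the rule. Section~\ref{sec4} deduces Theorems~\ref{thmA} and~\ref{thmB}.

\section{Proof of Theorem \ref{thmC}}\label{sec2}

Let $\Delta$ be the standard $n$-simplex. A \emph{coloured complex} is a finite simplicial complex $X$ with a simplicial map $\chi:X\to\Delta$ that is injective on each simplex. For example, the barycentric subdivision of a complex of dimension at most $n$ is coloured by dimension.

We write $\bC(X)=C(X)/C(X^{(1)})$ for the chain complex of $X$ with the groups in degrees $0$ and $1$ replaced by zero. If $S$ is a simplex or a set of simplices, then $\bC(S)\subset\bC(X)$ is the subcomplex spanned by all their faces.

Let $\Sigma$ be a subdivision of $\Delta$ and $f:\Sigma\to\Delta$ a simplicial map. A simplex $\rho$ of $\Sigma$ is \emph{principal} in a face $\sigma$ of $\Delta$ if $\rho\subset\sigma$, $\dim\rho=\dim\sigma$, and $f$ is injective on $\rho$.

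\begin{proposition}\label{prop:rule}
For every $\delta>0$ there are a number $D>n$, a subdivision $\Sigma$ of $\Delta$ and a simplicial map $f:\Sigma\to\Delta$ such that:
\begin{itemize}
\item[(a)] Each face $\sigma$ has at most $(D/n)^{1+\delta}$ principal simplices, all disjoint from $\partial\sigma$.
\end{itemize}
Moreover, for every coloured complex $X$ there are a coloured complex $X^+$, a map $\psi:X\to X^+$, a non-empty finite set $\Omega_\tau$ for each simplex $\tau$ of $X$, and chain maps
\[\ep_\pi:\bC(X^+)\to\bC(X),\qquad \pi\in\Omega(X)=\prod_{\tau}\Omega_\tau,\]
with the following properties.
\begin{itemize}
\item[(b)] The map $\psi$ is simplicial on the subdivision $\chi^{-1}(\Sigma)$ of $X$, and $\chi\circ\psi=f\circ\chi$.
\item[(c)] If $z$ is a cycle of degree at least $2$ in $X$ and the cycle $z^+$ represents $\psi_*[z]$, then $\ep_\pi z^+$ is a cycle in $X$ homologous to $z$.
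\item[(d)] For each simplex $y$ of $X^+$ there is a simplex $\sigma(y)$ of $X$ with $\ep_\pi\bC(y)\subset\bC(\sigma(y))$ for all $\pi$. If $\pi$ and $\pi'$ differ only in the coordinate $\tau$, then $\ep_\pi-\ep_{\pi'}$ takes values in $\bC(\tau)$.
\item[(e)] Give a set of simplices the weight $\wt(S)=\sum_{y\in S}D^{n-\dim y}$. To each set $S$ of simplices of $X^+$ one can assign an element $\pi_S\in\Omega(X)$ and a set $S^-$ of simplices of $X$, with $\wt(S^-)\le\wt(S)/D$, so that the following holds. If $y\in S_1\cap\dots\cap S_r$, and each coordinate of $\pi$ agrees with that of at least one of $\pi_{S_1},\dots,\pi_{S_r}$, then
\[\ep_\pi\bC(y)\subset\bC(S_1^-\cup\dots\cup S_r^-).\]
\end{itemize}
\end{proposition}

Thus each $\ep_\pi$ undoes $\psi$ on homology, and a suitable $\ep_\pi$ shrinks any given set by the factor $D$. We assume the proposition for the rest of this section.

Fix an auxiliary Riemannian metric on $M$. Let $X_0$ be an iterated barycentric subdivision of a smooth triangulation of $M$. How fine it must be depends only on the auxiliary metric and the triangulation, and is specified in the proof of Lemma~\ref{lem:lower}. Put $X_{i+1}=X_i^+$ and $\chi_i=f^i\circ\chi:M\to\Delta$.

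We define subdivisions $\cP_i$ of $X_0$ into convex cells such that $\chi_i$ maps each cell $c$ affinely onto a face $\sigma_c$ of $\Delta$. Start with $\cP_0=X_0$. The \emph{children} of $c\in\cP_i$ are the cells $c\cap\chi_i^{-1}(\rho)$, where $\rho$ runs over the simplices of $\Sigma$ whose interior lies in the interior of $\sigma_c$. They form $\cP_{i+1}$. Let $K_i$ be the barycentric subdivision of $\cP_i$.

\begin{lemma}\label{lem:size}
The vertex degrees of $K_i$ are bounded independently of $i$, and $K_i$ has $O\big(i^n(D/n)^{(1+\delta)i}\big)$ simplices.
\end{lemma}

\begin{proof}
Call $\dim\sigma_c$ the \emph{rank} of $c$. A child has smaller rank than its parent unless $\rho$ is principal in $\sigma_c$. So every line of descent has at most $n$ non-principal steps. By (a), $\cP_i$ has $O\big(i^n(D/n)^{(1+\delta)i}\big)$ cells. It remains to bound the number of facets of a cell and the number of cells through a point.

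Each facet of a child is cut out by a facet of its parent or by a facet of $\rho$. At most $n+1$ facets of a cell $c$ map into $\partial\sigma_c$, since each of these is the preimage of a facet of $\sigma_c$. The number of the remaining facets does not increase at a principal step, and increases by at most $2n+2$ at any other step. Hence the number of facets is bounded.

Now fix $u\in M$. The cells containing $u$ form a forest under descent, with boundedly many roots and boundedly many children at each node. If $\chi_i(u)$ is interior to a principal simplex of $\sigma_c$, then $c$ has only one child in this forest. Otherwise, each of its children $c'$ in the forest either has smaller rank or satisfies $\chi_{i+1}(u)\in\partial\sigma_{c'}$. In the second case, (a) shows that all children of $c'$ containing $u$ have smaller rank. So every branching is followed by a drop in rank within two steps. A line of descent therefore branches at most $2n+2$ times, and the number of cells of $\cP_i$ containing $u$ is bounded.
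\end{proof}

\begin{lemma}\label{lem:lower}
For $2\le k\le n$, every essential family of $k$-cycles in $K_i$ has size at least $(2D)^{-n}(D/n)^i$.
\end{lemma}

\begin{proof}
Let $(P,\Theta)$ be a family of size $W<(2D)^{-n}(D/n)^i$. We show that $\Theta_*=0$. Passing to a skeleton, we may assume that $q=\dim P\le n-k$.

\emph{Step 1: chain maps to $X_0$.}
By (b), the composite $\psi^i:M\to X_i$ sends each simplex of $K_i$ into a simplex. Call the smallest such simplex its \emph{carrier}. By the acyclic carrier theorem, $\psi^i_*$ is induced by a chain map $\kappa$ that sends each simplex to a chain in its carrier. For $\pi=(\pi^0,\dots,\pi^{i-1})\in\prod_{j<i}\Omega(X_j)$, put
\[E_\pi=\ep_{\pi^0}\circ\dots\circ\ep_{\pi^{i-1}}\circ\kappa:\ \bC(K_i)\to\bC(X_0).\]
We regard $\pi$ as having one coordinate $\pi_\tau$ for each simplex $\tau$ of $X_0\sqcup\dots\sqcup X_{i-1}$. Properties (c) and (d) give:
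\begin{itemize}
\item[(i)] $E_\pi$ sends each cycle of degree at least $2$ to a cycle homologous to it in $M$.
\item[(ii)] If $\pi$ and $\pi'$ differ in one coordinate, then $E_\pi-E_{\pi'}$ takes values in the chains of a single simplex of $X_0$.
\end{itemize}

\emph{Step 2: choosing $\pi$ along $P$.}
Given a triangulation of $P$, let $u_a$ be the barycentric coordinate of $u\in P$ at the vertex $a$, and put $A(u)=\{a:u_a\ge1/(2n)\}$. This set spans a simplex, so it has fewer than $n$ elements. Call a function $S$ from $P$ to finite sets \emph{semicontinuous} if every $u_0$ has a neighbourhood on which $S(u)\subset S(u_0)$. The function $A$ is semicontinuous. Write $A_0$ for this function for the original triangulation of $P$.

Let $S^i(u)$ be the set of carriers of all simplices that occur in the chains $\Theta(p)$ with $p\subset A_0(u)$. It is semicontinuous and has weight at most $(2D)^nW$.

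Suppose a semicontinuous family $S^{j+1}(u)$ of sets of simplices of $X_{j+1}$ is given. Subdivide $P$ so finely that, for each vertex $a$, some value $S_a$ of $S^{j+1}$ contains $S^{j+1}(u)$ for all $u$ in the star of $a$. Using this subdivision, put
\[S^j(u)=\bigcup_{a\in A(u)}S_a^-.\]
This family is semicontinuous, and its largest weight is at most $n/D$ times that of $S^{j+1}$.

For each simplex $\tau$ of $X_j$, choose constants $c_{\tau,a}\in(0,1/(2n))$. Let $\pi_\tau(u)$ be the $\tau$-coordinate of $\pi_{S_a}$, where $a$ is a vertex maximizing $u_a+c_{\tau,a}$. Such a vertex belongs to $A(u)$. So (e) gives
\[\ep_{\pi^j(u)}\bC(S^{j+1}(u))\subset\bC(S^j(u)).\]

After $i$ steps we reach sets $S^0(u)$ of weight less than $1$, which must be empty. Therefore
\begin{equation}\label{eq:kill}
E_{\pi(u)}\Theta(p)=0\qquad\text{whenever }p\subset A_0(u).
\end{equation}

The function $\pi_\tau$ is locally constant off the closed set $Z_\tau$ on which $u_a+c_{\tau,a}=u_b+c_{\tau,b}$ for some $a\neq b$. The subdivisions do not depend on the constants, and a piecewise linear map $P\to\R^{q+1}$ has image of measure zero. So for generic constants no point lies in $q+1$ of the sets $Z_\tau$.

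\emph{Step 3: comparison with a constant $\pi$.}
Fix any $\pi^\circ$, and choose distinct times $t_\tau\in(0,1)$. On $P\times[0,1]$, let $\pi_\tau(u,t)$ equal $\pi^\circ_\tau$ for $t<t_\tau$ and $\pi_\tau(u)$ for $t\ge t_\tau$. Near any point, at most $q+1$ coordinates are non-constant. Let $P'$ be a triangulation of $P\times[0,1]$, with both ends as subcomplexes, so fine that the same is true on each simplex.

Send each vertex $(u,t)$ of $P'$ to a vertex of $P$ at which $u$ has its largest barycentric coordinate. If $P'$ is fine enough, this defines a simplicial approximation $a:P'\to P$ to the projection, and $a(p)\subset A_0(u)$ for every vertex $(u,t)$ of a simplex $p$. Let $\pi(p)$ be the value of $\pi$ at some vertex of $p$, and define chains in $X_0$ by
\[\Theta'(p)=E_{\pi(p)}\Theta(a_\#p),\qquad e(p)=\partial\Theta'(p)+\Theta'(\partial p).\]
On $P\times\{0\}$ we have $\Theta'=E_{\pi^\circ}\Theta a_\#$. On $P\times\{1\}$ we have $\Theta'=0$, by \eqref{eq:kill}. By (i), $e$ vanishes on vertices. If $\dim p\ge1$, then
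\[e(p)=\sum_{p'}\big(E_{\pi(p)}-E_{\pi(p')}\big)\Theta(a_\#p'),\]
where $p'$ runs over the facets of $p$. So $e$ vanishes on both ends, and by (ii) each $e(p)$ lies in a union of at most $n^2$ simplices of $X_0$.

We now choose Lipschitz chains $\gamma(p)$ in $M$, by induction on $\dim p$, with
\[\partial\gamma(p)=e(p)+\gamma(\partial p).\]
We take $\gamma=0$ on vertices and on both ends. The right side is a cycle because $\partial e(p)=e(\partial p)$. By the isoperimetric inequality of Federer and Fleming \cite{FF,Fl}, cycles of positive dimension and sufficiently small mass in the auxiliary metric bound chains of mass as small as we like. The induction has at most $n$ stages, and each right side has at most $n+1$ terms. So it can be carried out once the simplices of $X_0$ are small enough, independently of $i$ and $\Theta$.

The map $\Theta'+\gamma$ commutes with $\partial$. It equals $E_{\pi^\circ}\Theta a_\#$ on one end of $P\times[0,1]$ and zero on the other. Hence $E_{\pi^\circ}\Theta$ is zero on homology, and by (i) so is $\Theta$.
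\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $N_i$ be the number of $n$-simplices of $K_i$. Lemma~\ref{lem:lower}, applied to the fundamental cycle, shows that $N_i\to\infty$. Since $(1+\delta)(1-\delta)<1$, Lemma~\ref{lem:size} gives $N_i^{1-\delta}\le(2D)^{-n}(D/n)^i$ for all large $i$. These $K_i$ have the required properties.
\end{proof}

\section{Proof of Proposition \ref{prop:rule}}\label{sec3}

We first prove two lemmas about group rings. We then define the sets $\Omega_\tau$, construct the rule at the level of integral chains, and realize it by a map.

For a finite $\Z_2$-vector space $U$, let $I\subset\Z[U]$ be the augmentation ideal of the integral group ring. We have $2I\subset I^2$, since $([\xi]-[0])^2=-2([\xi]-[0])$. The same identity gives $I^{r+1}\subset2I$ when $\dim U=r$. Every subspace $U'$ is a retract of $U$, so membership of an element of $\Z[U']$ in $I^m$ means the same in $\Z[U']$ as in $\Z[U]$. We write $\|\cdot\|$ for the sum of the absolute values of the coefficients.

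Call a chain complex $C$ of finite $\Z_2$-vector spaces \emph{admissible} if it is concentrated in degrees $2,\dots,n$. Let $\cK(C)$ be the simplicial group given by the Dold--Kan correspondence. Its $d$-simplices are the chain maps $C(\Delta^d)\to C$, and its homotopy groups are the homology groups of $C$.

Let $Y(C)$ be the $\Delta$-complex with one cell for each simplex of $\cK(C)$, degenerate or not. It has the homotopy type of $\cK(C)$. It has one vertex and one edge, and it is simply connected. Its integral cellular chain groups are the group rings $\Z[\cK(C)_d]$. The $m$-th powers of their augmentation ideals form a subcomplex $I^m(C)$. The homology of $I(C)$ is the reduced integral homology of $Y(C)$, which is a finite 2-group in each degree by Serre's theorem.

\begin{lemma}\label{lem:ideal}
There are integers $m_0\ge m_1\ge\dots\ge m_{2n+1}>n$, depending only on $n$, such that for every admissible $C$, each cycle of degree at most $n$ in $I^{m_r}(C)$ bounds in $I^{m_{r+1}}(C)$.
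\end{lemma}

\begin{proof}
Given $m>n$, it is enough to find $m'\ge m$ such that cycles of degree at most $n$ in $I^{m'}(C)$ bound in $I^m(C)$.

First fix $C$. Let $2^e$ annihilate the homology of $I(C)$ in degrees at most $n$, and take $m'$ so large that $I^{m'}\subset2^{m+e}I$ in those degrees. A cycle in $I^{m'}$ then has the form $2^{m+e}z$ with $z$ a cycle in $I$. So it bounds in $2^mI\subset I^m$.

To make $m'$ independent of $C$, write $C$ as a direct sum of complexes $C^i$, each equal to $\Z_2$ in one degree or to an isomorphism $\Z_2\to\Z_2$. Then
\[I(C)=\bigoplus_{J\neq\emptyset}I_J,\qquad I_J=\bigotimes_{i\in J}I(C^i),\]
with tensor products taken in each simplicial degree. The projections onto the summands are integer combinations of maps induced by coordinate projections of $C$. So they preserve $I^{m'}$, and we may treat each summand separately.

If $|J|\ge m$, then $I_J\subset I^m(C)$, and $I_J$ has no homology in degrees at most $n$ by the Eilenberg--Zilber and K\"unneth theorems. If $|J|<m$, the cycle lies in $I^{m'}(\bigoplus_{i\in J}C^i)$. There are finitely many such complexes up to isomorphism, so one $m'$ serves for all of them.
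\end{proof}

Put $m=m_0$ and $B=4^m$. Let $\K=\Z_2[z]/(h)$ be a finite field, and let $O=(\Z/B)[z]/(\tilde h)$ for a monic lift $\tilde h$ of $h$. Then $O/2O=\K$, and every element of $O$ with non-zero residue is a unit. The next lemma carries Lagrange interpolation over to the group ring.

\begin{lemma}\label{lem:interp}
There are integers $0\le n_{\lambda,\beta}<B$, indexed by $\lambda\in O$ and linear maps $\beta:\K\to\Z_2$, with the following property. For a finite $\Z_2$-vector space $U$ and $F\in U\otimes\K$, put
\[\langle\lambda,F\rangle=\sum_\beta n_{\lambda,\beta}\big([\beta F]-[0]\big)\in\Z[U].\]
Then $\langle1,\xi\otimes1\rangle\equiv[\xi]-[0]$ modulo $I^m$. Moreover, for any $T\subset\K$ and $\omega\in\K$ there are weights $\lambda_x\in O$, $x\in T$, such that
\[\sum_{x\in T}\langle\lambda\lambda_x,F(x)\rangle\equiv\langle\lambda,F(\omega)\rangle\pmod{I^m}\]
for every $\lambda\in O$ and every polynomial $F$ of degree less than $|T|/B$ with coefficients in $U\otimes\K$.
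\end{lemma}

\begin{proof}
Write $|y|\in\{0,1\}\subset\Z$ for the lift of $y\in\Z_2$. For $\alpha\in U^*$, let $|\alpha|:\Z[U]\to\Z$ be the additive map $[\xi]\mapsto|\alpha(\xi)|$. We claim that
\begin{equation}\label{eq:crit}
\text{if $\mu\in I$ and $B$ divides $|\alpha|(\mu)$ for all $\alpha\in U^*$, then $\mu\in I^m$.}
\end{equation}
Choose a basis $\xi_i$ of $U$ and write $\mu=\sum_{J\ne\emptyset}c_J\prod_{i\in J}([\xi_i]-[0])$. Apply the character $(-1)^\alpha$, where $\alpha(\xi_i)=1$ exactly for $i\in A$. This gives $\sum_{J\subset A}(-2)^{|J|}c_J=-2|\alpha|(\mu)$. By M\"obius inversion, $B$ divides every $2^{|J|}c_J$. So $2^m$ divides $c_J$ when $|J|<m$, and \eqref{eq:crit} follows from $2I\subset I^2$.

For $y\in\K$, put $g(y)=\tilde y^B\in O$, where $\tilde y$ is any lift of $y$. Repeated squaring shows that this does not depend on the lift. Write $y=\sum y_ib_i$ in a basis of $\K$, with $y_i\in\{0,1\}$. Expanding the power gives
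\[g(y)=\sum_{J\neq\emptyset}g_J\prod_{i\in J}y_i,\qquad g_J\in2^{|J|-1}O.\]
Indeed, $B$ is a power of two, so Legendre's formula shows that a multinomial coefficient $B!/(k_1!\cdots k_j!)$ with all $k_i>0$ is divisible by $2^{j-1}$. We also have the identity
\[2^{|J|-1}\prod_{i\in J}y_i=\sum_{\emptyset\ne J'\subset J}(-1)^{|J'|-1}\Big|\sum_{i\in J'}y_i \bmod 2\Big|.\]
Fix an additive map $\theta:O\to\Z/B$ with $\theta(1)=1$. The two formulas provide integers $n_{\lambda,\beta}$ with $\theta(\lambda g(y))=\sum_\beta n_{\lambda,\beta}|\beta y|$ in $\Z/B$ for all $y$. Extending $\alpha\in U^*$ to a $\K$-linear map on $U\otimes\K$, we obtain
\[|\alpha|\langle\lambda,F\rangle=\theta\big(\lambda\,g(\alpha F)\big)\quad\text{in }\Z/B.\]
Together with \eqref{eq:crit}, this proves the first assertion.

For the second, lift $\omega$ and the points of $T$ to $O$. The lifts of the points of $T$ have invertible differences. So Lagrange's formula gives weights with $\sum_x\lambda_xG(\tilde x)=G(\tilde\omega)$ for all polynomials $G$ over $O$ of degree less than $|T|$. Take for $G$ the $B$-th power of a lift of $\alpha F$. Then $\sum_x\lambda_xg(\alpha F(x))=g(\alpha F(\omega))$, and \eqref{eq:crit} applies again.
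\end{proof}

\subsection*{The polynomials}
We use three parameters, to be chosen in this order: a power of two $t$, an integer $R\ge2$, and an integer $s\ge2$. Let $\F$ be the field with $Q=2^{n+1}Bt$ elements, and let $\K=\F(\zeta)$ be its extension of degree $t^R$. Put $\omega_j=\zeta^{t^{j-1}}$ and $\omega=(\omega_1,\dots,\omega_R)$. Let $\Pi$ be the set of polynomials $P\in\K[z_1,\dots,z_R]$ of degree less than $t$ in each variable with $P(\omega)=1$. Then
\begin{equation}\label{eq:vanish}
\text{any fewer than $t^R$ points of $\F^R$ are zeros of a single $P\in\Pi$.}
\end{equation}
Indeed, a dimension count gives a non-zero polynomial over $\F$, of degree less than $t$ in each variable, that vanishes at these points. It does not vanish at $\omega$, because the values of its monomials at $\omega$ belong to the basis $1,\zeta,\dots,\zeta^{t^R-1}$ of $\K$ over $\F$ and are distinct. So we may normalize it.

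For $P\in\Pi$, put
\[\nabla_jP=P(z_1,\dots,z_j,\omega_{j+1},\dots,\omega_R)-P(z_1,\dots,z_{j-1},\omega_j,\dots,\omega_R).\]
Then $P=1+\sum_j\nabla_jP$, and $\nabla_jP$ vanishes when $z_j=\omega_j$. We will turn a polynomial on across a region of $\Delta$ by adding these terms one at a time.

Identify $\Delta$ radially with the cube complex $\{u\in[0,1]^{n+1}:\max u_i=1\}$, and regard the faces of $\Delta$ as sets of indices. Let $L=2R+1$, and let $G_\ell$ be the subdivision into cubes of side $L^{-\ell}$. For a vertex $v$ of $G_\ell$, let $\tau(v)$ be the face $\{i:v_i>1/2\}$.

We label the intervals of the corresponding subdivisions of $[0,1]$. The interval $[0,1]$, of level $0$, has no label. An interval of level $\ell-1$ splits into $L$ intervals of level $\ell$. The middle one inherits its label, if it has one. The two that lie $j$ steps from the middle get the label $(\ell,j)$, for $1\le j\le R$. An edge of $G_\ell$ has the label of the interval to which it projects.

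An \emph{address} is a point $x=(x^1,\dots,x^s)\in(\F^R)^s$. Its coordinates $x^\ell_j$ are indexed by the labels. A \emph{node} of level $\ell$, for $0\le\ell\le s$, is a tuple $(v,x^1,\dots,x^\ell)$ with $v$ a vertex of $G_\ell$. For $\ell<s$ we group these nodes into \emph{blocks}. Two nodes are in the same block if they have the same $v$ and differ only in coordinates whose labels occur on intervals of level $\ell$ having some $v_i$ as an endpoint. A block has at most $Q^{2n+2}$ nodes.

For a face $\tau$ of $\Delta$, let $\Omega_\tau$ be the set of all ways to assign a polynomial in $\Pi$ to each block with $\tau(v)=\tau$. Let $\cA$ be the space of $\Z_2$-valued functions on $\Omega(\Delta)=\prod_\tau\Omega_\tau$, so that $\cA\otimes\K$ is the space of $\K$-valued functions. Write $P_{\ell,v,x}$ for the polynomial assigned to the block of $(v,x^1,\dots,x^{\ell-1})$. For each node $(w,x)$ of level $s$, define $F(w,x)\in\cA\otimes\K$ by
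\begin{equation}\label{eq:F}
F(w,x)=\prod_{\ell=1}^s\ \prod_{v}\Big(1+\sum_{j\in J_\ell(v,w)}\nabla_jP_{\ell,v,x}(x^\ell)\Big).
\end{equation}
Here $v$ runs over the vertices of $G_{\ell-1}$, and
\[J_\ell(v,w)=\Big\{1\le j\le R:\ |w-v|_\infty<\Big(\frac12+\frac jL\Big)L^{1-\ell}\Big\}.\]
The factor indexed by $(\ell,v)$ equals $1$ unless
\begin{equation}\label{eq:near}
|w-v|_\infty<\Big(1-\frac1{2L}\Big)L^{1-\ell}.
\end{equation}
For each $\ell$, at most $2^{n+1}$ vertices $v$ satisfy \eqref{eq:near}.

\begin{lemma}\label{lem:F}
Put $D_0=(t^R/Q^{2n+2})^s$.
\begin{enumerate}
\item Let $ww'$ be an edge of $G_s$. If it has no label, then $F(w,x)=F(w',x)$. If it has the label $(\ell,j)$, then as functions of $x^\ell_j$ alone, $F(w,x)$ and $F(w',x)$ are polynomials of degree less than $Q/B$ with the same value at $\omega_j$.
\item Given fewer than $D_0$ nodes $(w,x)$ of level $s$ with $\tau(w)=\tau$, there is an element of $\Omega_\tau$ such that all the corresponding $F(w,x)$ vanish at every $\pi$ with this $\tau$-coordinate.
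\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose the edge is parallel to the $i$-th axis, and let $p\in[0,1]$ be the midpoint of its projection. The number $v_i\pm(\frac12+\frac jL)L^{1-\ell}$, when it lies in $[0,1]$, is the midpoint of an interval labelled $(\ell,j)$ at every level from $\ell$ on. So an index $j$ can belong to just one of $J_\ell(v,w)$ and $J_\ell(v,w')$ only if the edge has the label $(\ell,j)$. This settles the unlabelled case.

Suppose the label is $(\ell,j)$. The factors of \eqref{eq:F} of level less than $\ell$ do not involve $x^\ell_j$. Consider a factor $(\ell',v)$ with $\ell'>\ell$ that is non-trivial for $w$ or for $w'$, and put $h=L^{1-\ell'}$. The point $p$ is the midpoint of an interval of level $\ell'-1$ labelled $(\ell,j)$. By \eqref{eq:near} we have $|p-v_i|<3h/2$, so $v_i$ is an endpoint of that interval. By the definition of a block, this factor does not depend on $x^\ell_j$ either.

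Thus only the factors of level $\ell$ involve $x^\ell_j$. Their product has degree less than $2^{n+1}t=Q/B$ in this variable. The factors for $w$ and for $w'$ differ only by terms $\nabla_jP$, which vanish at $\omega_j$.

(2) The \emph{parent} of a node $(v,x^1,\dots,x^\ell)$ is $(v',x^1,\dots,x^{\ell-1})$, where $v'$ is the vertex of $G_{\ell-1}$ nearest to $v$. Since $L$ is odd, the ancestors of $(w,x)$ have vertices $w_\ell$ with $|w-w_\ell|_\infty<L^{-\ell}/2$ and $\tau(w_\ell)=\tau(w)$. In particular, the factor $(\ell,w_{\ell-1})$ of $F(w,x)$ is $P_{\ell,w_{\ell-1},x}(x^\ell)$.

Mark the given nodes. For $\ell=s,s-1,\dots,1$, treat each block of level $\ell-1$ with $\tau(v)=\tau$ as follows. If fewer than $t^R$ marked nodes of level $\ell$ have their parent in the block, use \eqref{eq:vanish} to assign to it a polynomial vanishing at all their points $x^\ell$. Otherwise, assign any polynomial and mark all the nodes of the block.

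At each step the number of marked nodes is multiplied by at most $Q^{2n+2}/t^R$. So no node of level $0$ is marked. Hence each given node has a marked ancestor, possibly itself, whose parent is unmarked. The corresponding factor of $F(w,x)$ is zero.
\end{proof}

\subsection*{The chain map}
For a coloured complex $X$, put $\Omega_\tau=\Omega_{\chi(\tau)}$ for each simplex $\tau$. Let $\cB(X)$ be the complex of all functions $b:\Omega(X)\to\bC(X)$ such that
\begin{equation}\label{eq:local}
b(\pi)-b(\pi')\in\bC(\tau)\quad\text{whenever $\pi$ and $\pi'$ differ only in the coordinate $\tau$.}
\end{equation}
This complex is admissible, and $\cB(X')\subset\cB(X)$ for every subcomplex $X'$. We write $Y_X=Y(\cB(X))$.

Triangulate $G_s$ without new vertices, and order the vertices. For each vertex $w$ choose an index $i(w)$ with $w_{i(w)}=1$. This defines a simplicial approximation to the identity of $\Delta$. For a $d$-simplex $\rho$ of the triangulation, let $\bar\rho$ be its image, a face of $\Delta$. Let $y_\rho\in\cK(\bC(\bar\rho))_d$ be the induced chain map.

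For $\xi\in\cA$ we have the simplex $y_\rho\otimes\xi$ of $\cK(\bC(\bar\rho)\otimes\cA)$. The map $\xi\mapsto y_\rho\otimes\xi$ induces a homomorphism of group rings, which we write as $\mu\mapsto y_\rho\mu$. It preserves each $I^r$ and is compatible with passing to faces of $\rho$. The simplices $y_\rho\otimes1$ define a map $\varphi:\Delta\to Y_\Delta$ with $\varphi(\sigma)\subset Y_\sigma$ for each face $\sigma$.

Let $w$ be a vertex of $\rho$, and let $\sigma$ be a face of $\Delta$ containing $\rho$. We claim that
\begin{equation}\label{eq:dep}
\bar\rho\subset\tau(w),\quad\text{and $F(w,x)$ depends only on the coordinates $\tau$ with }\bar\rho\subset\tau\subset\sigma.
\end{equation}
Let $v$ satisfy \eqref{eq:near}. If $w_i=0$ then $v_i=0$, so $\tau(v)\subset\sigma$. If $i\in\bar\rho$, then $w_i\ge1-L^{-2}$. For $\ell=1$ this forces $v_i=1$. For $\ell\ge2$ it gives $v_i>1-L^{-2}-L^{-1}>1/2$. This proves \eqref{eq:dep}. If $U\subset\cA$ consists of functions of the coordinates listed in \eqref{eq:dep}, then $\bC(\bar\rho)\otimes U\subset\cB(\sigma)$.

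At most $n$ labels occur on the edges of the smallest cube containing $\rho$. A \emph{cluster} of $\rho$ is a set of addresses obtained by letting these coordinates vary and fixing all the others. A cluster has at most $Q^n$ elements, and it is a disjoint union of clusters of any given face of $\rho$.

For a cluster $\Gamma$ of $\rho$, call the nodes $(w,x)$ with $w$ a vertex of $\rho$ and $x\in\Gamma$ the \emph{probes} of $(\rho,\Gamma)$. Let $U(\rho,\Gamma)\subset\cA$ be spanned by the functions $\beta F(w,x)$, over all these probes and all linear $\beta:\K\to\Z_2$. Put
\[C(\rho,\Gamma)=\bC(\bar\rho)\otimes U(\rho,\Gamma).\]
A cell of $Y_\sigma$ is \emph{light} if it lies in $Y(C(\rho,\Gamma))$ for some $\rho\subset\sigma$ and some cluster $\Gamma$ of $\rho$.

\begin{lemma}\label{lem:chain}
There is a chain map $\Psi$ from the integral chains of the triangulation of $G_s$ to those of $Y_\Delta$ with the following properties. If $\rho\subset\sigma$, then $\Psi(\rho)$ is a combination of light cells of $Y_\sigma$. We have $\|\Psi(\rho)\|\le C_1Q^{Rs}$ with $C_1$ independent of $s$. There is a chain homotopy from $\varphi_\#$ to $\Psi$ that sends chains in each face $\sigma$ to chains in $Y_\sigma$.
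\end{lemma}

\begin{proof}
Let $\lambda_j(\cdot)$ be the weights of Lemma~\ref{lem:interp} for $T=\F$ and the point $\omega_j$. Put
\[\mu(w,x)=\Big\langle\prod_{\ell,j}\lambda_j(x^\ell_j),\ F(w,x)\Big\rangle\in\Z[\cA].\]
Sum over the coordinates of $x^s$, one at a time. By Lemma~\ref{lem:interp}, modulo $I^m$ this replaces $x^s$ by $\omega$, which makes all the factors of level $s$ equal to $1$. Continuing with $x^{s-1},\dots,x^1$, we find that
\begin{equation}\label{eq:total}
\sum_x\mu(w,x)\equiv[1]-[0]\pmod{I^m}.
\end{equation}

Put $\mu(\rho,\Gamma)=\sum_{x\in\Gamma}\mu(w,x)$, where $w$ is the first vertex of $\rho$. Move $w$ along an edge of the smallest cube containing $\rho$. By Lemma~\ref{lem:F}(1) and Lemma~\ref{lem:interp}, the sum does not change modulo $I^m$. Hence, for each facet $\rho_i$ of $\rho$,
\begin{equation}\label{eq:cluster}
\mu(\rho,\Gamma)\equiv\sum_{\Gamma'\subset\Gamma}\mu(\rho_i,\Gamma')\pmod{I^m},
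\end{equation}
where $\Gamma'$ runs over the clusters of $\rho_i$ contained in $\Gamma$.

By induction on $d=\dim\rho$, we construct $d$-chains $\Psi(\rho,\Gamma)$ in $I(C(\rho,\Gamma))$ such that
\[\Psi(\rho,\Gamma)\equiv y_\rho\,\mu(\rho,\Gamma)\pmod{I^{m_d}},\qquad
\partial\Psi(\rho,\Gamma)=\sum_i(-1)^i\sum_{\Gamma'\subset\Gamma}\Psi(\rho_i,\Gamma').\]
For $d=0$ we take zero. For $d\ge1$, the prescribed boundary is a cycle in $I(C(\rho,\Gamma))$. By \eqref{eq:cluster}, it differs from $\partial(y_\rho\,\mu(\rho,\Gamma))$ by a cycle in $I^{m_{d-1}}$. Lemma~\ref{lem:ideal} fills this cycle in $I^{m_d}(C(\rho,\Gamma))$. Add a filling of least norm to $y_\rho\,\mu(\rho,\Gamma)$.

The dimension of $C(\rho,\Gamma)$ and the norm of $\mu(\rho,\Gamma)$ are bounded independently of $s$. By induction, so is the norm of the cycle to be filled. Up to isomorphism, the filling problems therefore belong to a finite list that does not depend on $s$. So $\|\Psi(\rho,\Gamma)\|$ is bounded independently of $s$.

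Now put $\Psi(\rho)=[0]+\sum_\Gamma\Psi(\rho,\Gamma)$, where $[0]$ is the zero simplex of dimension $d$. This is a chain map. It uses only light cells and satisfies the stated bound.

By \eqref{eq:dep} and \eqref{eq:total}, $\Psi(\rho)-[y_\rho\otimes1]$ lies in $I^{m_n}(\cB(\sigma))$, where $\sigma$ is the smallest face containing $\rho$. By induction on $d$, Lemma~\ref{lem:ideal} gives chains $H(\rho)$ in $I^{m_{n+d+1}}(\cB(\sigma))$ with
\[\partial H(\rho)=\Psi(\rho)-\varphi_\#(\rho)-H(\partial\rho).\]
This is the required chain homotopy.
\end{proof}

\subsection*{The subdivision}
We return to the usual linear structure on $\Delta$. For an oriented face $\sigma$, let $\Psi(\sigma)$ and $H(\sigma)$ be the values of $\Psi$ and $H$ on its fundamental chain.

\begin{lemma}\label{lem:realize}
There are a subdivision $\Sigma$ of $\Delta$ and a simplicial map $\psi$ from $\Sigma$ to the second barycentric subdivision of $Y_\Delta$ with the following properties. The map $\psi$ is homotopic to $\varphi$ by a homotopy that keeps each face $\sigma$ in $Y_\sigma$. The interior of each face $\sigma$ of dimension $j\ge1$ contains $\|\Psi(\sigma)\|$ disjoint $j$-simplices, each twice barycentrically subdivided and mapped onto a light $j$-cell of $Y_\sigma$ by its characteristic map. The rest of $\sigma$ is mapped into the $(j-1)$-skeleton of $Y_\sigma$.
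\end{lemma}

\begin{proof}
We first realize $H$ by a cellular homotopy of $\varphi$, one face at a time. Let $\dim\sigma=j$, and suppose the homotopy is defined on $\sigma\times\{0\}\cup\partial\sigma\times[0,1]$. Extend it to $\sigma\times[0,1]$ by a retraction, so that the image lies in $Y_\sigma^{(j)}$. Then take a boundary connected sum, along $\sigma\times\{1\}$, with the characteristic maps of the cells of $H(\sigma)$, counted with signs and multiplicities. On vertices $H=0$ and there is nothing to add. The homotopy ends at a cellular map that induces the chain map $\sigma\mapsto\Psi(\sigma)$.

Next, the Hurewicz map
\[\pi_j\big(Y_\sigma^{(j)},Y_\sigma^{(j-1)}\big)\to C_j(Y_\sigma;\Z)\]
is bijective for every $j\ge1$. For $j=1$ this holds because $Y_\sigma^{(1)}$ is a circle with one vertex. For $j=2$ it follows from the five lemma, since $Y_\sigma^{(2)}$ is simply connected. For $j\ge3$ it is the relative Hurewicz theorem.

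Proceed through the faces in order of dimension. Extend the triangulation already chosen on $\partial\sigma$ to $\sigma$ so that the interior contains $\|\Psi(\sigma)\|$ disjoint twice subdivided simplices. Map them onto the cells of $\Psi(\sigma)$ with the correct signs. Since $Y_\sigma^{(j-1)}$ is connected, this extends to a map sending the rest of $\sigma$ into $Y_\sigma^{(j-1)}$. By the previous paragraph, the result is homotopic to our map as a map of pairs. After inserting the track of $\partial\sigma$ in a collar, it is homotopic to our map relative to $\partial\sigma$.

The relative simplicial approximation theorem \cite{Ze}, applied to the part that maps into $Y_\sigma^{(j-1)}$, makes the map simplicial without changing it on $\partial\sigma$ or on the chosen simplices. These homotopies take place in $Y_\sigma^{(j)}$. So they extend over each larger face $\sigma'$ within $Y_{\sigma'}$, and they do not change the induced chain map.
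\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rule}]
Let $X$ be a coloured complex. The colouring identifies each simplex $\sigma$ of $X$ with a face of $\Delta$, and so defines the light cells of $Y_\sigma\subset Y_X$. Form the subcomplex of $Y_X$ that contains, for each $\sigma$,
\begin{itemize}
\item all cells of $Y_\sigma$ of dimension less than $\dim\sigma$, and
\item the light cells of $Y_\sigma$ of dimension $\dim\sigma$.
\end{itemize}
Let $X^+$ be its second barycentric subdivision. This is a finite simplicial complex, coloured by dimension. The copies of the map of Lemma~\ref{lem:realize} fit together to give $\psi:X\to X^+$. Define $f=\chi\circ\psi$ using the case $X=\Delta$. Then (b) holds.

A $d$-cell of $Y_X$ is a chain map $C(\Delta^d)\to\cB(X)$. Evaluate it on the top simplex of $\Delta^d$ and then at $\pi$. This defines a chain map from the mod 2 cellular chains of $Y_X$ to $\bC(X)$. Let $\ep_\pi$ be its composite with a chain homotopy inverse to subdivision that sends each simplex to a chain in the smallest closed cell containing it.

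The map $\psi$ is homotopic in $Y_X$ to the map assembled from copies of $\varphi$. Evaluation composed with $\varphi_\#$ is induced by the simplicial approximation $w\mapsto i(w)$ to the identity. So, in the notation of (c), $\ep_\pi z^+-z$ is a boundary in $\bC(X)$. In degrees at least $2$, boundaries in $\bC(X)$ are boundaries in $C(X)$. This proves (c).

For each simplex $y$ of $X^+$, choose a simplex $\sigma(y)$ of $X$ and a cell of $Y_{\sigma(y)}$, of one of the two kinds listed above, that contains $y$. Then (d) follows from this choice and from \eqref{eq:local}.

We turn to (e), with
\[D=\frac{D_0}{(n+1)Q^n}.\]
If the cell chosen for $y$ is of the first kind, then $\dim y<\dim\sigma(y)$. If it is of the second kind, then $\dim y\le\dim\sigma(y)$, and we choose a pair $(\rho,\Gamma)$ showing that the cell is light. In that case $\ep_\pi\bC(y)\subset\bC(\bar\rho)$, and $\ep_\pi\bC(y)=0$ if $F(w,x)$ vanishes at $\pi$ for every probe of $(\rho,\Gamma)$. There are at most $(n+1)Q^n$ probes. We \emph{charge} the probe $(w,x)$ of $y$ to the face of $\sigma(y)$ whose colours are $\tau(w)$. By \eqref{eq:dep}, this face contains $\bar\rho$.

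Given $S$, call a simplex $\tau$ of $X$ \emph{overloaded} if the elements of $S$ charge at least $D_0$ probes to it, counted with multiplicity. If $\tau$ is not overloaded, use Lemma~\ref{lem:F}(2) to choose the $\tau$-coordinate of $\pi_S$ so that $F$ vanishes at all probes charged to $\tau$. Choose the other coordinates arbitrarily. Let $S^-$ consist of
\begin{itemize}
\item the simplices $\sigma(y)$ for all $y\in S$ of the first kind, and
\item for each overloaded $\tau$, one simplex $\sigma(y)$ of least weight among those $y\in S$ that charge a probe to $\tau$.
\end{itemize}
Each simplex in the first list has weight at most $\wt(y)/D$. The second list has total weight at most $(n+1)Q^n/D_0=1/D$ times that of the elements of $S$ of the second kind. So $\wt(S^-)\le\wt(S)/D$. Every overloaded simplex is a face of an element of $S^-$.

Let $y$, $S_1,\dots,S_r$ and $\pi$ be as in (e). If $y$ is of the first kind, then $\sigma(y)\in S_1^-$ and we are done. Suppose it is of the second kind. If one of its probes is charged to a simplex that is overloaded for some $S_i$, then $\ep_\pi\bC(y)\subset\bC(\bar\rho)\subset\bC(S_i^-)$. Otherwise, $F(w,x)$ vanishes at $\pi$ for each of its probes, whichever $\pi_{S_i}$ supplies the relevant coordinate. Then $\ep_\pi\bC(y)=0$. This proves (e).

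It remains to choose the parameters. By Lemma~\ref{lem:realize}, the principal simplices of a face $\sigma$ of positive dimension lie in its $\|\Psi(\sigma)\|$ chosen interior simplices. By Lemma~\ref{lem:chain}, there are at most $C_2(L^nQ^R)^s$ of them, with $C_2$ independent of $s$. Recall that $Q=2^{n+1}Bt$, where $B$ depends only on $n$. Choose $t$ with $Q<t^{1+\delta}$. Then choose $R$ so large that
\[(2R+1)^nQ^R<\big(t^R/Q^{2n+2}\big)^{1+\delta}.\]
For large $s$ we have $D>n$ and $C_2(L^nQ^R)^s\le(D/n)^{1+\delta}$. This proves (a).
\end{proof}

\section{Proof of Theorems \ref{thmA} and \ref{thmB}}\label{sec4}

Let $K$ be one of the triangulations given by Theorem~\ref{thmC} with $\delta/2$ in place of $\delta$. The constants below do not depend on which one is chosen.

\begin{proof}[Proof of Theorem \ref{thmA}]
We use a known smoothing fact; see the appendix of \cite{MW}. If a smooth triangulation of $M$ has vertex degrees at most $\Lambda$, then $M$ has a metric with curvatures in $[-1,1]$ and injectivity radius at least $1$ that is $C(n,\Lambda)$-bilipschitz homeomorphic to the standard piecewise flat metric.

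We recall the reason. By smoothing theory \cite{HM}, the smoothings of a $j$-handle that are prescribed near its attaching region fall into finitely many concordance classes, since $\pi_j(PL/O)$ is finite. Concordances extend, and concordant smoothings are diffeomorphic. There are finitely many types of stars. So, by induction over the handles of the triangulation, we may assume that the smoothing takes one of finitely many forms on each star. Choose a metric and a cutoff function for each form, add, and rescale.

Give $M$ this metric. Its volume $V$ is comparable to $N$. Consider a sweep-out by $k$-cycles of mass at most $W$. Almgren's construction of the gluing homomorphism, on a fine triangulation of the parameter space $P$, gives a map $\Theta$ from the chains of $P$ to flat chains in $M$. It raises degrees by $k$, commutes with $\partial$, and is non-zero on homology. Every $\Theta(p)$ has mass at most $W$. A non-bounding $k$-cycle of mass $W$ gives such a map as well, with $P$ a point.

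The deformation theorem \cite{FF,Fl} says that if a chain $c$ has simplicial boundary, then $c+\tilde c=\partial b$ for a simplicial chain $\tilde c$ and a chain $b$ whose masses are at most a constant times that of $c$. Apply it to $c=\Theta(p)+b(\partial p)$, by induction on $\dim p$. This gives simplicial chains $\tilde\Theta(p)$ and chains $b(p)$, all of mass $O(W)$, with
\[\partial b(p)=\Theta(p)+\tilde\Theta(p)+b(\partial p).\]
The induction continues because $\partial c=\tilde\Theta(\partial p)$. Thus $\tilde\Theta$ is an essential family of $k$-cycles in $K$ of size $O(W)$. By Theorem~\ref{thmC}, $W\ge cV^{1-\delta/2}$ for a constant $c>0$. This exceeds $V^{1-\delta}$ when $V$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $\Phi:M\to\R^{n-2}\subset S^{n-2}$ be continuous, and suppose that each point lies in the images of at most $W$ of the $n$-simplices of $K$. By compactness, every subset of $S^{n-2}$ of sufficiently small diameter meets at most $W$ of these images. Take a much finer triangulation of $S^{n-2}$, and a simplicial approximation $\Phi'$ to $\Phi$ on a subdivision $K'$ of $K$.

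For a simplex $e$ of $S^{n-2}$, let $1_e$ be its indicator cochain and $e^*$ its dual cell. Put
\[\Theta(e^*)=[K']\frown\Phi'^{\#}(1_e).\]
This chain has degree $\dim e^*+2$. The map $\Theta$ commutes with $\partial$, and it sends the fundamental cycle of the dual complex to $[K']$.

Precompose $\Theta$ with a chain homotopy inverse to the barycentric subdivision of the dual complex, and postcompose it with one for the subdivision $K'$ of $K$. Choose both to respect cells. The result is an essential family of 2-cycles in $K$. Each of its chains lies in $n$-simplices of $K$ whose images under $\Phi$ meet one small set. So its size is at most $2^{n+1}W$. By Theorem~\ref{thmC}, $2^{n+1}W\ge N^{1-\delta/2}$, and hence $W\ge N^{1-\delta}$ for large $N$.
\end{proof}

\paragraph{Further Work:} The construction loses a factor at each iteration, so it does not give linear bounds. It also needs the spaces $Y_\sigma$ to be simply connected, so it says nothing about families of curves.

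\paragraph{Question.} For $n\ge4$, does $S^n$ have triangulations of bounded degree, with arbitrarily many simplices, such that every continuous map to $\R^{n-2}$ has a fibre meeting a fixed proportion of the $n$-simplices? For $n\ge3$, does Theorem~\ref{thmB} hold with $\R^{n-1}$ in place of $\R^{n-2}$?

\end{document}
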